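\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbf R}
\newcommand{\Hn}{\mathbf H^n}
\newcommand{\W}{\mathbf W}
\newcommand{\Ru}{\mathcal R}
\newcommand{\Lie}{\mathcal L}
\newcommand{\norm}[1]{\| #1 \|}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\supp}{supp}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{corollary}[Theorem]{Corollary}
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{prop}[Theorem]{Proposition}

\numberwithin{equation}{section}

\title{Compactness of integral currents in Heisenberg groups
and the Rumin complex%
\footnote{2020 Mathematics Subject Classification: Primary 49Q15,
Secondary 53C17, 28A75, 58J10}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
We prove the compactness and boundary rectifiability theorems of Federer
and Fleming for intrinsically rectifiable currents of every dimension in
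the Heisenberg groups, and hence in all contact manifolds. This solves
the Plateau problem for such currents. In the middle dimension, where the
boundary operator has order two, the proof uses a description of Rumin's
operator by contact vector fields.
\end{abstract}

\section{Introduction}

One of the basic problems of sub-Riemannian geometry is to find a surface
of least area with a given boundary. In Euclidean space this was done by
Federer and Fleming \cite{FF}, by means of two theorems on currents. The
compactness theorem says that integer rectifiable currents with bounded
mass and boundary mass subconverge to an integer rectifiable current. The
boundary rectifiability theorem says that the boundary of an integer
rectifiable current is integer rectifiable as soon as it has finite mass.

In the Heisenberg group $\Hn$, the rectifiability of the reduced boundary
of a set of finite perimeter was proved by Franchi, Serapioni and Serra
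Cassano \cite{FSSC1}. The same authors then defined regular submanifolds
and rectifiable currents of every dimension \cite{FSSC2}, with Rumin's
complex \cite{Rumin} in the role of the de Rham complex. Canarecci
\cite{Canarecci} studied slices of these currents with a compactness
theorem in view. Vittone \cite{Vittone} proved a constancy theorem for
them, and used it to show that intrinsic Lipschitz graphs of low
codimension are rectifiable. Julia and Pansu \cite{JP} proved that normal
currents are compact in the flat topology.

This work leaves open whether a limit of integer rectifiable currents is
rectifiable. In dimension $k\le n$ there is no difficulty, because a
Heisenberg current is then an ordinary current tangent to the contact
distribution. For $k>n$ the currents live on sets that may be fractal in
the Euclidean sense, and the metric currents of Ambrosio and Kirchheim
\cite{AK} all vanish (see \cite{FP}). To our knowledge, neither theorem
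of Federer and Fleming was known in this range, apart from what follows
from the theory of perimeter. The hardest case is $k=n+1$. There the
boundary operator has order two, so even the product of a normal current
with a smooth function need not be normal.

In this paper we prove both theorems, for all $n$ and $k$ (Theorems
\ref{thm:compactness} and \ref{thm:boundary}). They follow from a
criterion which says that a normal current of dimension $k>n$ is integer
rectifiable if and only if its slices by horizontal planes are sums of
points with integer weights (Theorem \ref{thm:rect}). The existence of
mass-minimizing integral currents is then immediate (Corollary
\ref{cor:plateau}). We do not address their regularity.

Our treatment of the middle dimension has a parallel in the deformation theory
of Akahori, Garfield and Lee \cite{AGL}. They recover a vector field that
preserves the contact structure from its transversal component, by a
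first-order operator $\rho$. Composing $\rho$ with the deformation
operator gives an operator of order two, and contraction into a closed
form identifies it with Rumin's operator $D$. A Laplacian of order four
then supplies a Hodge theory for the resulting complex. We use a real
analogue of their identification,
$$
D(ua)=\Lie_{\rho(u)}(\theta\wedge a),
$$
twice: to show that tangent currents are planes, and to show that
boundaries have integer multiplicity. The corresponding Hodge theory,
which in the real case is due to Rumin, gives the strong convergence that
keeps slices integral in the limit.

Several ideas are borrowed. The approach to compactness by blowing
up is White's \cite{White1}, and rectifiability criteria in terms of
slices are due to White, Ambrosio--Kirchheim and Jerrard
\cite{White2,AK,Jerrard}. The closest precedent for Lemma \ref{lemma:key}
is Vittone's analysis of blow-ups \cite{Vittone}. There the current is
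known in advance to be an intrinsic Lipschitz graph, whereas here that is
what must be proved.

\section{Background and Notation}

We write $\Hn$ for $\R^n\times\R^n\times\R$ with the product
$$
(x,y,t)(x',y',t')=(x+x',\,y+y',\,t+t'+y\cdot x').
$$
The vector fields $X_j=\partial_{x_j}+y_j\partial_t$,
$Y_j=\partial_{y_j}$, $Z=\partial_t$ and the contact form
$\theta=dt-y\cdot dx$ are left invariant. Let $V$ be the span of the
$X_j$ and $Y_j$, which we declare orthonormal. It carries the symplectic
form $\omega=d\theta=\sum dx_j\wedge dy_j$. Every linear symplectic map of
$V$ lifts to an automorphism of $\Hn$ that preserves $\theta$. We write
$d_Hu$ for the restriction of $du$ to $V$. The dilations are
$\delta_r(x,y,t)=(rx,ry,r^2t)$, and the homogeneous dimension is $Q=2n+2$.

We fix a left-invariant homogeneous distance $d$ with the Besicovitch
covering property; such distances exist by \cite{LDR}. The usual
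differentiation theorems then hold for all Radon measures, with respect
to the closed balls $B(p,r)$.

A \emph{vertical plane} is a subgroup $\W=W\times\R$, where $W$ is a
subspace of $V$. An isotropic subspace $\Lambda\subset V$ of dimension
$m$ will be identified with the abelian subgroup $\exp\Lambda$, whose
cosets $p\Lambda$ are tangent to $\ker\theta$. After a unitary change of
coordinates, $\Lambda$ is spanned by $Y_1,\dots,Y_m$. We then write
$p=(q,v)$, where $v=(y_1,\dots,y_m)$ and $q$ stands for the other
coordinates, and we call these coordinates \emph{adapted} to $\Lambda$.
The cosets are the sets on which $q$ is constant. The measure $dq$ on the
space of cosets is invariant under left translations, and it is
homogeneous of degree $Q-m$.

Next we recall the Rumin complex $(\Ru^*,d_c)$. For $j\le n$, $\Ru^j$ is
the space of $j$-forms modulo the ideal generated by $\theta$ and
$d\theta$. Its elements are functions with values in
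$$
E^j=\Lambda^jV^*/\,\omega\wedge\Lambda^{j-2}V^* .
$$
For $j>n$, $\Ru^j$ consists of the $j$-forms $\eta$ with
$\theta\wedge\eta=d\theta\wedge\eta=0$. The differential $d_c$ is induced
by $d$, except in degree $n$. There it is the operator $D$ that sends a
class to $d\eta$, where $\eta$ is a representative with
$d\eta\in\Ru^{n+1}$. The complex is natural under contact
diffeomorphisms, and it computes de Rham cohomology. The dilation
$\delta_r$ multiplies the left-invariant elements of $\Ru^j$ by $r^j$ if
$j\le n$, and by $r^{j+1}$ if $j>n$.

An element $\tau\in E^j$ has a value $\tau(\Lambda)$ on each oriented
isotropic $j$-plane. These planes form a connected real-analytic
manifold, and the symplectic group acts irreducibly on $E^j$. Hence
$\tau=0$ if $\tau(\Lambda)$ vanishes on a nonempty open set of planes.

Finally, the contact vector field with transversal component $u$ is
$$
\rho(u)=uZ+\sum_j\big((X_ju)Y_j-(Y_ju)X_j\big).
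$$
It satisfies $\Lie_{\rho(u)}\theta=(Zu)\theta$. The next lemma is the
real counterpart of the commutative diagram in \cite[Section 4]{AGL}.

\begin{lemma}\label{lemma:D}
If $\theta\wedge a\in\Ru^{n+1}$ is closed, then
$D(ua)=\Lie_{\rho(u)}(\theta\wedge a)$ for every smooth function $u$.
\end{lemma}

\begin{proof}
The contraction of $\rho(u)$ into $\theta\wedge a$ equals $ua$ modulo
$\theta$. By Cartan's formula its exterior derivative is
$\Lie_{\rho(u)}(\theta\wedge a)$, and this lies in $\Ru^{n+1}$ because
the flow of $\rho(u)$ is contact.
\end{proof}

When $a$ has constant coefficients, the right-hand side is computed from
\begin{equation}\label{eqn:Lie}
\Lie_{\rho(u)}\theta=(Zu)\theta,\qquad
\Lie_{\rho(u)}dx_j=-d(Y_ju),\qquad
\Lie_{\rho(u)}dy_j=d(X_ju).
\end{equation}

\section{Review of currents in the Heisenberg group}

Let $U\subset\Hn$ be open. A \emph{$k$-current} in $U$ is a continuous
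linear functional $T$ on the compactly supported elements of $\Ru^k$, and
$\partial T(\eta)=T(d_c\eta)$. Throughout the paper,
$$
m=2n+1-k
$$
is the codimension. The wedge product pairs $\Ru^m$ perfectly with
$\Ru^k$, so we may regard $T$ as a distributional section of $\Ru^m$, and
then $\partial T=\pm d_cT$. If $T$ has order zero, we say that it has
locally finite mass, and we write $T=\tau\norm T$, where $\norm T$ is a
Radon measure and $|\tau|=1$. We call $T$ \emph{normal} if $T$ and
$\partial T$ have locally finite mass.

For $k\le n$, a $k$-current is an ordinary current that annihilates the
ideal of $\theta$ and $d\theta$. We call it integer rectifiable if it is
so in the sense of Federer and Fleming. For $m=0$, the integer
rectifiable currents are the locally integrable functions with integer
values.

Now let $1\le m\le n$. A \emph{regular submanifold} $S$ of codimension
$m$ is locally the zero set of a continuous map $f$ to $\R^m$ such that
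$d_Hf$ is continuous and of rank $m$. Its tangent plane is
$T_pS=\ker d_Hf(p)\times\R$. Its unit conormal $\nu_S$ is the
normalization of $d_Hf_1\wedge\dots\wedge d_Hf_m$. The area measure
$\sigma_S$ is the spherical Hausdorff measure of dimension $k+1$ on $S$,
for a suitable homogeneous distance, multiplied by a constant. The
constant is chosen so that the following implicit function theorem and
area formula hold as stated.

\begin{prop}[\cite{FSSC2}; see also \cite{Vittone}]\label{prop:area}
For each $p\in S$ there is an isotropic $m$-plane $\Lambda$ with
$\nu_S(p)(\Lambda)\ne0$. For any such $\Lambda$, in adapted coordinates,
$S$ is near $p$ the graph of a continuous function $v=\varphi(q)$, and
$|\nu_S(\Lambda)|\,\sigma_S$ is the image of $dq$ under
$q\mapsto(q,\varphi(q))$.
\end{prop}

Put $[S]=\nu_S\sigma_S$. For an oriented $C^1$ submanifold transverse to
$\ker\theta$, and in particular for a vertical plane, this is the usual
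current of integration. A current of locally finite mass is
\emph{integer rectifiable} if it has the form
$\sum_i\Theta_i[S_i]\res A_i$, with integers $\Theta_i$ and disjoint
Borel sets $A_i\subset S_i$. Its mass is then comparable to its
$(k+1)$-dimensional Hausdorff measure, counted with multiplicity.

We write $T_{p,r}$ for the push-forward of $T$ by
$p'\mapsto\delta_{1/r}(p^{-1}p')$. If $T$ is normal, $k>n$ and $r\le1$,
then
\begin{equation}\label{eqn:scaling}
\begin{aligned}
\norm{T_{p,r}}(B(0,s))&=r^{-k-1}\norm T(B(p,rs)),\\
\norm{\partial T_{p,r}}(B(0,s))&\le r^{-k}\norm{\partial T}(B(p,rs)).
\end{aligned}
\end{equation}
The rescalings of $f$ at $p$ converge locally uniformly to $d_Hf(p)$. So
Proposition \ref{prop:area} shows that the rescalings of $\sigma_S$
converge to Lebesgue measure on $T_pS$, and that $[S]_{p,r}\to[T_pS]$.

\begin{lemma}\label{lemma:contact}
Contact diffeomorphisms take integer rectifiable currents to integer
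rectifiable currents.
\end{lemma}

\begin{proof}
Only the case $1\le m\le n$ needs proof. A contact diffeomorphism $\Psi$
is locally bi-Lipschitz and takes a regular submanifold $S$ to a regular
submanifold $S'$. Hence $\Psi_*[S]=\tau'\sigma_{S'}$ with $\tau'$ locally
bounded. By Taylor's theorem, the rescalings of $\Psi$ at $p\in S$
converge smoothly to an automorphism that takes $T_pS$ to
$T_{\Psi(p)}S'$. The rescalings of $\Psi_*[S]$ at $\Psi(p)$ therefore
converge to $\pm[T_{\Psi(p)}S']$. It follows that $\tau'=\pm\nu_{S'}$ in
$E^m$ at every Lebesgue point of $\tau'$.
\end{proof}

We need one more result. In coordinates adapted to $\Lambda$, consider
the cones
$$
C_\alpha=\{(q,v): d(0,(q,0))\le\alpha|v|\},\qquad\alpha>0,
$$
whose intersection is $\Lambda$. A set $A$ is an \emph{intrinsic
Lipschitz graph} if, for some $\alpha$, we have $A\cap pC_\alpha=\{p\}$
for all $p\in A$. The extension and Lusin theorems of \cite{Vittone} give
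the following.

\begin{Theorem}[Vittone]\label{thm:vittone}
If $1\le m\le n$, every intrinsic Lipschitz graph is covered by countably
many regular submanifolds of codimension $m$, up to a set of
$(k+1)$-dimensional Hausdorff measure zero.
\end{Theorem}

\section{Currents with integer slices}

In this section we introduce a class of currents that contains the
integer rectifiable ones and that behaves well under limits and
boundaries. We assume that $m\le n$.

Let $T=\tau\norm T$, and let $\Lambda$ be an oriented isotropic
$m$-plane. The \emph{component} of $T$ along $\Lambda$ is the signed
measure $T_\Lambda=\tau(\Lambda)\norm T$. We say that $T$ has
\emph{integer slices} if, for every $\Lambda$, in adapted coordinates,
$$
T_\Lambda=\int T_q\,dq,\qquad |T_\Lambda|=\int|T_q|\,dq,
$$
where $T_q$ is a locally finite sum of Dirac masses with integer weights
on the coset over $q$. This property is preserved by left translations
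and dilations. For $m=0$ it just says that $T$ is integer rectifiable.

\begin{lemma}\label{lemma:rect-slices}
Integer rectifiable currents have integer slices.
\end{lemma}

\begin{proof}
The part of $A_i$ on which $\nu_{S_i}(\Lambda)=0$ does not contribute to
$T_\Lambda$. By Proposition \ref{prop:area}, the rest splits into
countably many Borel pieces of graphs, and on each of them $T_\Lambda$ is
$\pm\Theta_i$ times the image of $dq$. Almost every slice is locally
finite because $T$ has locally finite mass.
\end{proof}

It is convenient to test slices on boxes. A \emph{box}
$\Delta\subset\Lambda$ is a product of bounded half-open intervals in the
coordinates $v$. For a smooth section $T$ of $\Ru^m$, put
$$
T[\Delta](p)=\int_{p\Delta}T ,
$$
for all $p$ with $p\overline\Delta\subset U$. This is an integral of
right translates of $T_\Lambda$. So it extends to distributions, and it
is continuous on locally integrable sections and on measures. If $T$ has
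integer slices, then $T[\Delta](q,v)=T_q(v+\Delta)$. The forms $\theta$
and $d\theta$ vanish on $p\Delta$, so Stokes' theorem gives
\begin{equation}\label{eqn:stokes}
(d_c\gamma)[\Delta]=\sum\pm\gamma[\Delta']
\end{equation}
for sections $\gamma$ of $\Ru^{m-1}$. The sum is over the faces $\Delta'$
of $\Delta$, and each term is a right translate of a term of the kind
just defined. By continuity, \eqref{eqn:stokes} holds for distributions
$\gamma$.

\begin{lemma}\label{lemma:boxes}
A current $T$ of locally finite mass has integer slices if and only if
every $T[\Delta]$ is a locally integrable function with integer values.
\end{lemma}

\begin{proof}
We have seen that the condition is necessary. For the converse, work in a
relatively compact product neighborhood, and disintegrate
$T_\Lambda=\int T_q\,d\kappa(q)$, where $\kappa=dq+\kappa_s$ and
$\kappa_s$ is singular. Then
$$
T[\Delta]=T_q(v+\Delta)\,d\kappa(q)\,dv .
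$$
Let $\Delta$ run through the rational boxes. For almost every $v$, the
number $T_q(v+\Delta)$ is zero for $\kappa_s$-almost every $q$, and is an
integer for Lebesgue-almost every $q$. Approximating endpoints from
below, we get the same conclusions for all boxes at once. In the first
case $T_q=0$. In the second, $|T_q|$ is an integer on each dyadic box,
being the limit of an increasing sequence of integers. So $T_q$ is a
finite sum of Dirac masses with integer weights.
\end{proof}

\begin{corollary}\label{cor:boundary-slices}
If $m<n$ and $T$ is normal with integer slices, then $\partial T$ has
integer slices.
\end{corollary}

\begin{proof}
Apply \eqref{eqn:stokes} to $\gamma=T$ and boxes of dimension $m+1$.
\end{proof}

\section{Strong convergence and the compactness theorem}

We can now state our main results. The first is a converse to Lemma
\ref{lemma:rect-slices}.

\begin{Theorem}[Rectifiability]\label{thm:rect}
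Every normal current of dimension $k>n$ with integer slices is integer
rectifiable.
\end{Theorem}

The proof occupies the next section. Both for that proof and for the
applications, we need to know that slices converge strongly.

Rumin's Laplacian is $d_cd_c^*+d_c^*d_c$ outside the two middle degrees,
and
$$
(d_cd_c^*)^2+D^*D,\qquad DD^*+(d_c^*d_c)^2
$$
in degrees $n$ and $n+1$. It is maximally hypoelliptic \cite{Rumin}. Its
fundamental solution gives the following homotopy formula \cite{BFP}: on
compactly supported sections of $\Ru^m$,
\begin{equation}\label{eqn:homotopy}
I=d_cK_0+K_0'd_c ,
\end{equation}
where $K_0$ and $K_0'$ are left-invariant convolution operators whose
kernels are smooth away from the origin and homogeneous of degree $1-Q$
or $2-Q$. In particular, the kernels are locally integrable. The next
statement is a local form of the flat compactness of \cite{JP}.

\begin{prop}\label{prop:strong}
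Let $m\le n$. Suppose that $T_j\to T$ weakly in $U$, and that
$\norm{T_j}+\norm{\partial T_j}$ is bounded on each compact set. Then,
for every box $\Delta$, the difference $T_j[\Delta]-T[\Delta]$ is a
function, and it tends to zero in $L^1_{\rm loc}$.
\end{prop}

\begin{proof}
Multiply the kernels in \eqref{eqn:homotopy} by a smooth function that
equals $1$ near the origin and is supported in $B(0,\epsilon)$. This
gives
$$
I=d_cK+K'd_c+G,\qquad G=d_c(K_0-K)+(K_0'-K')d_c .
$$
The kernel of $G$ is smooth by the second formula, and it is supported in
$B(0,\epsilon)$ by the first. So the identity applies to distributions in
$U$, at distance greater than $\epsilon$ from the complement.

Put $P_j=T_j-T$. Both $P_j$ and $d_cP_j$ tend weakly to zero, with
locally bounded mass. Convolution with a compactly supported integrable
kernel takes such a sequence to one that tends to zero in
$L^1_{\rm loc}$, as one sees by approximating the kernel in $L^1$ by a
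continuous one. By \eqref{eqn:stokes},
$$
P_j[\Delta]=\sum\pm(KP_j)[\Delta']+(K'd_cP_j+GP_j)[\Delta],
$$
and every term on the right tends to zero in $L^1_{\rm loc}$. Since
$\epsilon$ is arbitrary, this proves the proposition.
\end{proof}

\begin{Theorem}[Compactness]\label{thm:compactness}
Let $0\le k\le 2n+1$, and let $T_j$ be integer rectifiable $k$-currents
in an open set $U\subset\Hn$. If $\norm{T_j}+\norm{\partial T_j}$ is
bounded on each compact set, then a subsequence converges weakly to a
normal, integer rectifiable current.
\end{Theorem}

\begin{proof}
For $k\le n$ this is the theorem of Federer and Fleming, so let $k>n$. A
subsequence converges weakly to a normal current $T$. By Lemma
\ref{lemma:rect-slices} and Proposition \ref{prop:strong}, each
$T[\Delta]$ is a limit in $L^1_{\rm loc}$ of functions with integer
values. So $T$ has integer slices by Lemma \ref{lemma:boxes}, and Theorem
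\ref{thm:rect} applies.
\end{proof}

\begin{Theorem}[Boundary rectifiability]\label{thm:boundary}
Let $T$ be an integer rectifiable $k$-current in $U$. If $\partial T$ has
locally finite mass, then it is integer rectifiable. When $k=n+1$, it is
carried by countably many Legendrian submanifolds of class $C^1$.
\end{Theorem}

For $k\le n$ this is again due to Federer and Fleming. For $k\ge n+2$ it
follows from Lemma \ref{lemma:rect-slices}, Corollary
\ref{cor:boundary-slices} and Theorem \ref{thm:rect}. The case $k=n+1$
needs a different argument, which is given in Section \ref{sect:middle}.

\section{Proof of the rectifiability theorem}

We may assume that $1\le m\le n$. Write $T=\tau\mu$ with $\mu=\norm T$.
There are finitely many isotropic planes such that every nonzero element
of $E^m$ is nonzero on one of them. So it is enough to fix one plane
$\Lambda$ and to study $T$ on the set where $\tau(\Lambda)\ne0$.

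For integers $\Theta\ne0$ and $i\ge1$, let $A_{\Theta,i}$ be the Borel
set of points $p$ such that the slice through $p$ has an atom of weight
$\Theta$ at $p$ and no other atom in $B(p,1/i)$. These sets carry
$T_\Lambda$. We call a point $p$ with $\tau(p)(\Lambda)\ne0$ \emph{good}
if the following hold.
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item With respect to $\mu$, it is a Lebesgue point of $\tau$ and a
density point of one of the sets $A=A_{\Theta,i}$.
\item $\limsup_{r\to0}\norm{\partial T}(B(p,r))/\mu(B(p,r))<\infty$.
\item $\liminf_{r\to0}r^{-Q}\mu(B(p,r))>0$.
\end{enumerate}
By the differentiation theorems, $\mu$-almost every point with
$\tau(\Lambda)\ne0$ is good.

\begin{lemma}\label{lemma:density}
At a good point $p$, the ratio $r^{-k-1}\mu(B(p,r))$ stays between two
positive constants as $r\to0$.
\end{lemma}

\begin{proof}
For small $r$, each coset of $\Lambda$ meets $A\cap B(p,r)$ at most once.
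The cosets that meet $B(p,r)$ have measure $Cr^{Q-m}=Cr^{k+1}$. Hence
$|T_\Lambda|(A\cap B(p,r))\le C|\Theta|r^{k+1}$. By (a), the left-hand
side is asymptotic to $|\tau(p)(\Lambda)|\,\mu(B(p,r))$. This gives the
upper bound.

For the lower bound, suppose that $r_j\to0$ and
$\epsilon_j=r_j^{-k-1}\mu(B(p,r_j))\to0$. We claim that
\begin{equation}\label{eqn:decay}
\mu(B(p,r_j/2))/\mu(B(p,r_j))\to0 .
\end{equation}
The currents $P_j=T_{p,r_j}/\epsilon_j$ have mass $1$ on $B(0,1)$, and
their boundary masses there tend to zero by (b) and \eqref{eqn:scaling}.
Along a subsequence, $\norm{P_j}$ converges to a measure $\mu_\infty$ in
the interior of this ball. By (a), $P_j$ converges to
$P=\tau(p)\mu_\infty$. The functions $P_j[\Delta]$ are locally bounded in
$L^1$, and their values are integer multiples of $1/\epsilon_j$. So they
tend to zero locally in measure. By Proposition \ref{prop:strong},
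$P[\Delta]=0$ for all $\Delta$, and hence $P_\Lambda=0$. Since
$\tau(p)(\Lambda)\ne0$, we get $\mu_\infty=0$. This proves
\eqref{eqn:decay}.

Consequently there is an $\epsilon>0$ such that, whenever $r<\epsilon$
and $\mu(B(p,r))<\epsilon r^{k+1}$, we have
$$
\mu(B(p,r/2))\le2^{-Q-1}\mu(B(p,r)).
$$
The hypothesis then holds at $r/2$ as well, and iteration contradicts
(c). So $\mu(B(p,r))\ge\epsilon r^{k+1}$ for all $r<\epsilon$.
\end{proof}

The heart of the proof is the following classification.

\begin{lemma}[Key Lemma]\label{lemma:key}
Let $P=\tau_0\lambda$ be a current on all of $\Hn$, where $\tau_0\in E^m$
is constant and $\lambda$ is a positive Radon measure with
$0\in\supp\lambda$. Suppose that $\partial P=0$, that $P$ has integer
slices, and that $\tau_0(\Lambda)\ne0$. Suppose also that almost every
slice along $\Lambda$ is either zero or a single atom of weight $\Theta$.
Then $P=\Theta[\W]$ for an oriented vertical plane $\W$ with
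$\W\cap\Lambda=\{0\}$.
\end{lemma}

\begin{proof}
We first show that $\lambda$ is a multiple of Lebesgue measure on a
vertical plane complementary to $\Lambda$.

{\sc The case $m<n$.}
Let $N$ be the space of $\xi\in V^*$ such that $\xi\wedge\tau_0=0$ in
$E^{m+1}$, and let $W\subset V$ be its annihilator. The equation
$\partial P=0$ says that $d_H\lambda$ takes its values in $N$. So
$\lambda$ is annihilated by the left-invariant vector fields in $W$.

We claim that no nonzero $\xi\in N$ vanishes on $\Lambda$. Write
$\xi=\omega(e,\cdot)$, and let $\Lambda'$ be an isotropic $m$-plane in
$\ker\xi$ that does not contain $e$. There is a vector $w$ that is
$\omega$-orthogonal to $\Lambda'$ and has $\xi(w)\ne0$. Evaluating
$\xi\wedge\tau_0$ on the isotropic plane $\Lambda'+\R w$ gives
$\tau_0(\Lambda')=0$. Now suppose that $\Lambda\subset\ker\xi$. If
$e\notin\Lambda$, we have a contradiction at once. If $e\in\Lambda$,
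choose $e'\notin\Lambda$ that is $\omega$-orthogonal to $\Lambda$, which
is possible because $m<n$. Replacing $e$ by $e+se'$ in a basis of
$\Lambda$ exhibits $\Lambda$ as a limit of planes $\Lambda'$ as above.
Again $\tau_0(\Lambda)=0$, and the claim follows.

Thus $W+\Lambda=V$, and $\dim W\ge2n-m>n$. In particular $W$ is not
isotropic, so $Z$ is a bracket of elements of $W$. Hence $\lambda$ is
invariant under the normal subgroup $\W=W\times\R$. A single atom is not
invariant under any nonzero translation, so $W\cap\Lambda=0$. Now
$\lambda$ is the product of Lebesgue measure on $\W$ with a measure on
$V/W\cong\Lambda$, and the slices are proportional to translates of the
latter. It is therefore a single atom, which lies at the origin because
$0\in\supp\lambda$.

{\sc The case $m=n$.}
In adapted coordinates $q=(x,t)$ and $v=y$. By hypothesis, $\lambda$ is a
constant multiple of the image of $dq\res E$ under
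$q\mapsto(q,\varphi(q))$, for some measurable set $E$ and measurable map
$\varphi$. In particular,
\begin{equation}\label{eqn:tube}
\lambda(\{q\in K\})<\infty\quad\text{for every compact }K\subset\R^{n+1}.
\end{equation}
For a constant $n$-form $a$ on $V$ with $\omega\wedge a=0$, define the
number $\langle a\rangle$ by
$P(u\,\theta\wedge a)=\langle a\rangle\int u\,d\lambda$. We will use the
forms
$$
dx=dx_1\wedge\dots\wedge dx_n,\qquad
a_\xi=d(\xi\cdot y)\wedge\iota_\xi\,dx\quad(\xi\in\R^n).
$$
We have $\langle dx\rangle=\pm\tau_0(\Lambda)\ne0$. Since $a_\xi$ is
quadratic in $\xi$, there is a symmetric matrix $J$ with
$\langle a_\xi\rangle=(\xi\cdot J\xi)\langle dx\rangle$. The automorphism
$$
(x,y,t)\mapsto(x,\ y-Jx,\ t-\tfrac12x\cdot Jx)
$$
fixes $\Lambda$ pointwise, preserves $dq$, and replaces $a_\xi$ by
$a_\xi-(\xi\cdot J\xi)\,dx$. We may therefore assume that
$\langle a_\xi\rangle=0$ for all $\xi$.

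Fix a unit vector $\xi$, and rotate $x$ and $y$ simultaneously so that
$\xi$ is the first basis vector. Let $u$ be a smooth, compactly supported
function of $(x,t,y_1)$. Lemma \ref{lemma:D} and \eqref{eqn:Lie} give
\begin{equation}\label{eqn:two}
\begin{aligned}
D(u\,dx)&=(Zu-X_1Y_1u)\,\theta\wedge dx-(Y_1^2u)\,\theta\wedge a_\xi,\\
D(u\,a_\xi)&=(X_1^2u)\,\theta\wedge dx
 +(Zu+Y_1X_1u)\,\theta\wedge a_\xi .
\end{aligned}
\end{equation}
To apply $\partial P=0$, we must cut off in the variables
$y'=(y_2,\dots,y_n)$. Replace $u$ by $\chi(y'/r)u$, where $\chi$ is
smooth, has compact support, and equals $1$ on the unit ball. We obtain
$\chi(y'/r)$ times the right-hand sides of \eqref{eqn:two}, together with
terms in which $\chi$ is differentiated. Each of these has a factor $1/r$
or $1/r^2$. It involves at most one of the fields $X_j$, whose
coefficient $y_j$ is $O(r)$ on the support. So the extra terms are
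uniformly bounded, and they are supported where $|y'|\ge r$ and $q$ lies
in a fixed compact set. By \eqref{eqn:tube}, their contribution tends to
zero as $r\to\infty$.

Let $\bar\lambda$ be the image of $\lambda$ in the space of $(x,t,y_1)$.
It is a Radon measure by \eqref{eqn:tube}. We have shown that
$$
(Z+Y_1X_1)\bar\lambda=0,\qquad X_1^2\bar\lambda=0 .
$$
For $u\ge0$, the second equation says that
$s\mapsto\int u\circ e^{sX_1}\,d\bar\lambda$ is an affine function on
$\R$. It is nonnegative, so it is constant. Thus $X_1\bar\lambda=0$, and
the first equation gives $Z\bar\lambda=0$. Hence $\bar\lambda$ is
invariant under translations in $t$ and in $x_1$. In other words, up to
null sets, $E$ and $\xi\cdot\varphi$ are invariant under translations in
$t$, and under translations of $x$ in the direction $\xi$.

This holds for every $\xi$. So $E$ has full measure, $\varphi$ depends
only on $x$, and
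$$
(\varphi(x)-\varphi(x'))\cdot(x-x')=0
\quad\text{for almost every }(x,x').
$$
Choose $n+1$ affinely independent points $x'$ for which this holds for
almost every $x$, and subtract one of the resulting equations from the
others. We find that $\varphi$ agrees almost everywhere with an affine
map. That map is linear, because $0\in\supp\lambda$. So $\lambda$ is a
multiple of Lebesgue measure on the vertical plane
$\W=\{y=\varphi(x)\}$.

{\sc The orientation.}
In both cases we now have $\lambda=c\,\sigma_\W$ with $c>0$. Orient $\W$
so that $\nu_\W(\Lambda)>0$. For $\Lambda'$ near $\Lambda$, the slices of
$P$ along $\Lambda'$ are single atoms of weight
$c\,\tau_0(\Lambda')/\nu_\W(\Lambda')$. This weight is an integer and
depends continuously on $\Lambda'$, so it equals $\Theta$. Thus
$c\tau_0-\Theta\nu_\W$ vanishes on an open set of isotropic planes, and
hence it is zero in $E^m$.
\end{proof}

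\begin{lemma}\label{lemma:tangent}
Let $p$ be a good point and let $r_j\to0$. Along a subsequence,
$T_{p,r_j}\to\Theta[\W]$ for an oriented vertical plane $\W$ with
$\W\cap\Lambda=\{0\}$, and $\norm{T_{p,r_j}}$ converges to a measure
whose support is $\W$.
\end{lemma}

\begin{proof}
By Lemma \ref{lemma:density}, a subsequence of $\norm{T_{p,r_j}}$
converges to a Radon measure $\lambda$ on $\Hn$ with $0\in\supp\lambda$.
By (a), $T_{p,r_j}\to P=\tau(p)\lambda$. By (b) and \eqref{eqn:scaling},
the boundary masses tend to zero locally, so $\partial P=0$. Proposition
\ref{prop:strong} and Lemma \ref{lemma:boxes} show that $P$ has integer
slices.

Now let $\Delta$ be a box in $\Lambda$. By (a), the difference between
$T_{p,r_j}[\Delta]$ and $(T\res A)_{p,r_j}[\Delta]$ tends to zero in
$L^1_{\rm loc}$. For large $j$, the second function takes only the values
$0$ and $\Theta$. So the same is true of $P[\Delta]$. As this holds for
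all boxes, almost every slice of $P$ along $\Lambda$ is zero or a single
atom of weight $\Theta$. The Key Lemma applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rect}]
Let $F_l$ be the set of good points $p$ such that
$\mu(B(p,r))\ge r^{k+1}/l$ for all $r<1/l$. By Lemma \ref{lemma:density},
every good point lies in some $F_l$. We claim that for each $p\in F_l$
there is a $j$ with
\begin{equation}\label{eqn:cone}
F_l\cap pC_{1/j}\cap B(p,1/j)=\{p\}.
\end{equation}
If not, choose $p_j\ne p$ in this intersection, and put $r_j=d(p,p_j)$.
Along a subsequence, $\delta_{1/r_j}(p^{-1}p_j)$ converges to a point
$z\in\Lambda$ with $d(0,z)=1$. The lower bound on $\mu$ at the points
$p_j$ shows that $z$ lies in the support of every limit of
$\norm{T_{p,r_j}}$. This contradicts Lemma \ref{lemma:tangent}.

Sort the points of $F_l$ according to $j$, and divide each class into
countably many sets of diameter less than $1/j$. By \eqref{eqn:cone},
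these sets are intrinsic Lipschitz graphs. The upper bound in Lemma
\ref{lemma:density} implies that $\mu$ is absolutely continuous with
respect to $(k+1)$-dimensional Hausdorff measure. So Theorem
\ref{thm:vittone}, applied for each of our finitely many planes
$\Lambda$, shows that $\mu$ is carried by disjoint Borel subsets $A_i$ of
regular submanifolds $S_i$. Moreover $\mu\res A_i=f\sigma_{S_i}$ for some
function $f$.

At $\mu$-almost every $p\in A_i$, the differentiation theorems show that
$T_{p,r}$ converges to $f(p)\tau(p)\,\sigma_{T_pS_i}$. By Lemma
\ref{lemma:tangent}, this limit has the form $\Theta[\W]$. Hence
$\W=T_pS_i$, and $f(p)\tau(p)=\pm\Theta\,\nu_{S_i}(p)$ in $E^m$. This
says that $T$ is integer rectifiable.
\end{proof}

\section{Boundaries in the middle dimension}
\label{sect:middle}

In this section we finish the proof of Theorem \ref{thm:boundary}. Let
$T$ be an integer rectifiable $(n+1)$-current, and suppose that
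$R=\partial T$ has locally finite mass. Then $R$ is an ordinary
$n$-current of locally finite mass, without boundary, that annihilates
the ideal of $\theta$ and $d\theta$. By the slicing theory of normal
currents \cite[4.3]{Federer},
$$
R(u\,dx)=\int R_x(u)\,dx ,
$$
where $R_x$ is a signed Radon measure in the variables $(y,t)$.

The planes on which $x$ is constant are not horizontal, so Corollary
\ref{cor:boundary-slices} has no direct analogue. Instead we will fill
out a box in such a plane by many thin layers, each swept out by a
contact flow.

\begin{prop}\label{prop:layers}
For almost every $x$, the measure $R_x$ is a locally finite sum of Dirac
masses with integer weights.
\end{prop}

\begin{proof}
Let $\Delta$ be a closed box in the variables $y$, let $b>0$, and put
$$
g(x,t)=R_x(\Delta\times[t-b,t]).
$$
This function is defined on the open set of $(x,t)$ for which
$\{x\}\times\Delta\times[t-b,t]\subset U$. By the last part of the proof
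of Lemma \ref{lemma:boxes}, it suffices to show that $g$ has integer
values almost everywhere. Fix a compact subset $K$ of its domain, and
consider smooth functions $\beta(x,t)$ supported in $K$.

Let $N$ be a large integer, and put $h=b/N$. Choose a smooth function
$\phi(y)$ that equals $h$ on $\Delta$, vanishes outside the
$\sqrt h$-neighborhood of $\Delta$, and satisfies
$$
0\le\phi\le h,\qquad|\nabla\phi|\le C\sqrt h,\qquad|\nabla^2\phi|\le C .
$$
The flow of $\rho(\phi)$ is
$$
\Psi_s(x,y,t)=\big(x-s\nabla\phi,\ y,\ t+s(\phi-y\cdot\nabla\phi)\big).
$$
For $0\le i<N$, put $\beta_i(x,t)=\beta(x,t+ih)$. The form
$\Omega_i=\beta_i\,\theta\wedge dx=\beta_i\,dt\wedge dx$ is a closed
element of $\Ru^{n+1}$. By Lemma \ref{lemma:D} and the naturality of $D$,
$$
\Psi_1^*\Omega_i-\Omega_i
=D\int_0^1\phi\,\Psi_s^*(\beta_i\,dx)\,ds .
$$
For large $N$, both sides and the integrand are supported in a fixed
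compact set $K'\subset U$. Applying $T$ and summing, we get
\begin{equation}\label{eqn:layers}
\sum_i(\Psi_{1*}T'-T')(\Omega_i)
=\sum_i\int_0^1R\big(\phi\,\Psi_s^*(\beta_i\,dx)\big)\,ds ,
\end{equation}
where $T'=T\res K'$.

By Lemmas \ref{lemma:contact} and \ref{lemma:rect-slices}, the compactly
supported currents $T'$ and $\Psi_{1*}T'$ have integer slices along the
span of $Y_1,\dots,Y_n$. So the left-hand side of \eqref{eqn:layers}
equals $\int\beta g_N\,dx\,dt$, where $g_N$ is an integrable function
with integer values that does not depend on $\beta$.

On the right-hand side, consider first the region $y\in\Delta$. There
$\phi=h$, and $\Psi_s$ is translation by $sh$ in $t$. This region
contributes
$$
\int\!\!\int_{y\in\Delta}\Big(\int_0^b\beta(x,t+s)\,ds\Big)\,dR_x\,dx
=\int\beta g\,dx\,dt .
$$
The forms $\Psi_s^*dx$ are bounded independently of $N$, because
$\nabla^2\phi$ is. So the remaining region contributes at most
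$$
C\,Nh\,\sup|\beta|\ \norm R
\big(K'\cap\{0<\mathrm{dist}(y,\Delta)\le\sqrt h\}\big).
$$
Here $Nh=b$, and the sets decrease to the empty set as $N\to\infty$.
Hence $g_N\to g$ in $L^1$ on the interior of $K$, and so $g$ has integer
values.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:boundary} for $k=n+1$]
The passage from slices to graphs follows \cite{AK,Jerrard}. Fix an open
set $U'$ with compact closure in $U$, and let $\kappa$ be the image of
$\norm R\res U'$ under the projection $x$. For $u\in C_c^\infty(U')$ and
a test function $\beta(x)$, apply $\partial R=0$ to the form
$\beta u\,\iota_{\partial_{x_j}}dx$. Since $R$ annihilates $\theta$, we
find that the function $x\mapsto R_x(u)$ has bounded variation, and that
its variation measure is at most $C\sup|d_Hu|\,\kappa$. Let $M\kappa$ be
the Hardy--Littlewood maximal function of $\kappa$. The standard
pointwise estimate for such functions gives
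\begin{equation}\label{eqn:maximal}
|R_x(u)-R_{x'}(u)|\le
C\,\mathrm{Lip}(u)\,\big(M\kappa(x)+M\kappa(x')\big)\,|x-x'| ,
\end{equation}
where the Lipschitz constant refers to $d$. By approximation from a
countable family, \eqref{eqn:maximal} holds for all Lipschitz functions
$u$ with compact support in $U'$, provided that $x$ and $x'$ avoid a
fixed null set.

For such $x$ with $M\kappa(x)\le l$, consider the atoms $p$ of $R_x$ for
which $B(p,1/l)$ lies in $U'$ and contains no other atom of $R_x$. Let
$p=(x,y,t)$ and $p'=(x',y',t')$ be two points of this kind with
$d(p,p')<1/(2l)$. Take
$$
u=\max\big(0,\ d(p,p')-d(p,\cdot)\big).
$$
Then $|R_x(u)|\ge d(p,p')$ and $R_{x'}(u)=0$. So \eqref{eqn:maximal}
gives $d(p,p')\le Cl|x-x'|$, and therefore
$$
|y'-y|\le C_l|x'-x|,\qquad
|t'-t-y\cdot(x'-x)|\le C_l|x'-x|^2 .
$$
By Whitney's extension theorem, these points lie locally on the graph
$t=f(x)$, $y=\nabla f(x)$ of a function $f$ of class $C^{1,1}$. Outside a
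null set of $x$, the $1$-jet of $f$ agrees at each point with that of one
of countably many $C^2$ functions \cite[3.1.15]{Federer}. Letting $l$ and
$U'$ increase, we conclude that $R\res dx$ is carried by countably many
Legendrian submanifolds of class $C^1$.

Everything in this section applies equally after a unitary change of
coordinates, and finitely many unitary images of $dx$ span $E^n$. Hence
$\norm R$ itself is carried by countably many such submanifolds. A
locally normal $n$-current with this property is given by integration
over them with real multiplicities \cite[4.1.17, 4.1.31]{Federer}. At
almost every point, one of our images of $dx$ is nonzero on the tangent
plane. Up to sign, the multiplicity is then the weight of an atom in the
corresponding slice, and this is an integer by Proposition
\ref{prop:layers}.
\end{proof}

\section{The Plateau problem}

By Darboux's theorem and Lemma \ref{lemma:contact}, integer rectifiable
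currents are defined on every contact manifold $M$ of dimension $2n+1$.
Theorems \ref{thm:compactness} and \ref{thm:boundary} are local, so they
hold on $M$. Define mass by means of any continuous norm on the bundles
of the Rumin complex. Call a current \emph{integral} if it and its
boundary are integer rectifiable.

\begin{corollary}\label{cor:plateau}
Let $M$ be a contact manifold of dimension $2n+1$.
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item If $R$ is the boundary of an integral current of finite mass, then
among the integral currents with boundary $R$ there is one of least mass.
\item In $\Hn$, part {\rm(a)} applies to every smooth, closed, oriented
submanifold $R$ that is Legendrian, or that has dimension greater than
$n$.
\item If $M$ is closed and $k>n$, every class in the image of
$H_k(M,\mathbf Z)$ in $H_k(M,\R)$ contains an integral cycle of least
mass.
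\end{enumerate}
\end{corollary}

\begin{proof}
Mass is lower semicontinuous under weak convergence, and the boundary
operator is continuous. So (a) follows by applying Theorem
\ref{thm:compactness} to a minimizing sequence.

For (b) and (c), note that integration over a smooth simplex of dimension
$k>n$ is an integer rectifiable current. Indeed, the interior of the
simplex is a regular submanifold wherever it is transverse to
$\ker\theta$, and at the other points all forms in $\Ru^k$ vanish on it.
In (b), $R$ bounds a simplicial chain in a smooth triangulation of $\Hn$.
By Stokes' theorem, $R$ is also the boundary of this chain in the sense
of the Rumin complex. (In the Legendrian case we use that $\theta$ and
$d\theta$ vanish on $R$.) In (c), the class contains a simplicial cycle.
Closed forms in $\Ru^k$ represent all of $H^k(M,\R)$, so the class is
preserved under weak limits, and we conclude as in (a).
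\end{proof}

\end{document}
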